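\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{theorem*}{Theorem}
\newcommand\Mm{M_{\operatorname{mr}}}
\newcommand\LT{{}^LT}
\newcommand\pa{\partial}
\newcommand\ii{\sqrt{-1}\,}
\newcommand\ddb{\sqrt{-1}\,\partial\bar\partial}
\newcommand\cA{\mathcal A}
\newcommand\cS{\mathcal S}
\newcommand\cP{\mathcal P}
\newcommand\cH{\mathcal H}
\newcommand\tD{\widetilde D}
\newcommand\tr{\operatorname{tr}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}
\title[Metrics and semistable fibrations]
{Resolution of the K\"ahler--Einstein fiber metrics for a semistable fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Melrose and Zhu showed that the hyperbolic fiber metrics of a Lefschetz
fibration are log-smooth on a logarithmic resolution of the total space. We
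determine what becomes of this theorem for semistable degenerations of
canonically polarized manifolds of any dimension. The K\"ahler--Einstein
metrics always lift to be conormal and H\"older continuous of every order
less than one. They are polyhomogeneous if and only if the singular fiber has
no triple points, and the powers are then generated by the spectrum of the
double locus. In each fiber dimension greater than one there are examples
which are not Lipschitz and in which non-integral powers occur.
\end{abstract}

\maketitle

\section*{Introduction}

A Lefschetz fibration of a complex surface is the lowest-dimensional case of
a semistable degeneration, and the hyperbolic metrics on its fibers are the
lowest-dimensional case of the K\"ahler--Einstein metrics of Aubin and Yau
\cite{Au,Y1}. Melrose and Zhu \cite{MZ1}, refining a two-term expansion of
Obitsu and Wolpert \cite{OW}, constructed a real resolution of the total
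space on which the hyperbolic metrics have complete expansions in integral
powers and logarithms. Here we decide, in all dimensions, which semistable
degenerations admit a complete expansion on such a resolution.

Let $\psi:M\longrightarrow\mathbb D$ be a proper holomorphic map from a
complex manifold of dimension $n+1$ to a disk, which will be shrunk as
needed. We call $\psi$ a \emph{semistable fibration} if $K_{M/\mathbb D}$ is
relatively ample, the only singular fiber is $M_0=\psi^{-1}(0),$ and each
point of $M_0$ is the center of \emph{adapted coordinates}
$z_0,\dots,z_k,w_1,\dots,w_{n-k}$ in which $\psi$ is
\begin{equation}
t=z_0\cdots z_k.
\label{model}\end{equation}
The components of $M_0$ may intersect themselves. A \emph{triple point} is a
point at which $k\ge2.$ Each regular fiber carries a unique K\"ahler metric
with $\operatorname{Ric}=-g.$

The three steps of the resolution in \cite{MZ1} make sense in this
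generality. The branches of $M_0$ are blown up in the real sense, their
defining functions are replaced by $1/\log|z_i|^{-2},$ and then all corners
are blown up in order of increasing dimension. The result is a manifold with
corners $\Mm.$ It has a boundary hypersurface $B_j,$ possibly disconnected,
over the closure of the set $Y_j$ of points lying on exactly $j+1$ branches.
The fiber tangent bundle extends to a complex vector bundle $\LT\Mm,$
described in \S\ref{Model}. For $n=1$ these are the space and the bundle of
\cite{MZ1}, with $B_0=B_{\mathrm I}$ and $B_1=B_{\mathrm{II}}.$

If there are no triple points, the double locus $D=Y_1$ is a compact manifold
with ample canonical bundle. Its preimage $\tD$ in the normalization of $M_0$
is an unbranched double cover. Let $\lambda_i\ge0$ be the eigenvalues of the
Laplace--Beltrami operator of the K\"ahler--Einstein metric on $\tD,$ and set
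\begin{equation}
\nu_i=-\tfrac12+\sqrt{\tfrac94+\lambda_i},\qquad
\Gamma=\Big\{\text{finite sums }\sum m_i\nu_i;\ m_i\in\mathbb N_0\Big\}.
\label{Gamma}\end{equation}
The least of the $\nu_i$ is $1,$ and $\Gamma$ has finitely many elements in
each bounded interval. Our main result is:

\begin{theorem*}
Let $\psi$ be a semistable fibration, of any fiber dimension $n.$
\begin{enumerate}
\item The K\"ahler--Einstein fiber metrics extend to a positive definite
Hermitian metric on $\LT\Mm$ which is conormal and H\"older continuous of
every order $\delta<1.$
\item If $M_0$ has no triple points, this metric is polyhomogeneous, with all
exponents at $B_0$ and $B_1$ in $\Gamma.$
\item If $M_0$ has a triple point, the metric is not polyhomogeneous, either
on $\Mm$ or after any finite sequence of further blow-ups of boundary faces.
\end{enumerate}
For each $n\ge2$ there are fibrations without triple points for which the
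metric is not Lipschitz and its expansion contains a non-integral power.
\end{theorem*}

For $n=1$ there are no triple points, $\Gamma=\mathbb N_0,$ and the proof
returns the log-smoothness found in \cite{MZ1}; see \S\ref{Phg}. The last
assertion shows that the range of $\delta$ in (1) is optimal and that
`polyhomogeneous' in (2) cannot be replaced by `log-smooth' in any higher
dimension. We do not determine which elements of $\Gamma$ occur for a given
fibration.

A \emph{b-derivative} is a derivative by any number, possibly zero, of smooth
vector fields tangent to the boundary. A function is \emph{conormal} if all
its b-derivatives are bounded. It is \emph{polyhomogeneous} if, for each
boundary coordinate $\rho$ in each chart, it has an expansion
\begin{equation}
u\sim\sum_{a,p}\rho^a(\log\rho)^pu_{a,p},\qquad a\in\mathbb C,\ p\in\mathbb N_0.
\label{phg}\end{equation}
There are finitely many terms with $\Re a$ below any bound, and the
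coefficients are polyhomogeneous in the other variables. The remainders
vanish with their b-derivatives to increasing order in $\rho,$ with fixed
polynomial bounds in the other boundary coordinates. We use the standard
properties of these functions \cite{Me1}: they form an algebra stable under
b-derivatives and under lifting to the blow-up of a corner, the expansions at
two faces give the same double expansion at their intersection, and a smooth
function of continuous polyhomogeneous functions is polyhomogeneous. For a
metric all these terms refer to its coefficients in smooth frames.

The proof of (1) rests on the maximum principle, applied to derivatives of
the potential. It shows that over $B_j$ the metric is the product of the
complete K\"ahler--Einstein metrics of $Y_j$ and of the tube over a
$j$-simplex. The latter comes from a solution of
\begin{equation}
\det\nabla^2u_j=e^{u_j}
\label{realMA}\end{equation}
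on the simplex. For $j=1$ this is the plumbing metric, and (2) follows by
solving model problems alternately on $B_0$ and $B_1.$ The obstruction in (3)
is that $u_2$ is not polyhomogeneous. If it were, a single coefficient of its
expansion at a vertex, computed from the two adjacent edges, would be both
$1/\pi$ and $2/(3\pi).$

The local and global resolutions are described in \S\ref{Model} and
\S\ref{Global}, and (1) is proved in \S\ref{Bounds}. The linear problem is
solved formally in \S\ref{Formal} and (2) is deduced in \S\ref{Phg}. Part (3)
is proved in \S\ref{Triple} and the examples are given in \S\ref{Examples}.

For curves, the theorem of \cite{MZ1} was extended to the Deligne--Mumford
compactification in \cite{MZ2}; see also Mazzeo and Swoboda \cite{MS}. In
higher dimensions, convergence to the complete metric on $Y_0$ is due to Tian
\cite{Ti} when there are no triple points, and to Leung and Lu \cite{LL} and
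Ruan \cite{Ru} in general. We use Ruan's reference metric and frame. Zhang
\cite{Zh} obtained the collapsed limits near the strata along subsequences,
and equation \eqref{realMA} at the deepest ones; see also Sun \cite{Su}. For
the complete metric on the complement of a smooth divisor, Rochon and Zhang
\cite{RZ} proved polyhomogeneity, found the first logarithmic term and
pointed out that non-integral powers might occur. Our function spaces and
first barrier argument follow theirs, and Lemma~\ref{cusp} is their theorem.
The alternation between two faces comes from \cite{MZ1}, whose method
Benabida \cite{Be} has applied to Calabi--Yau conifolds.

\section{The normal crossing model}\label{Model}

In an adapted chart write
$$
z_i=e^{-\zeta_i},\quad \zeta_i=\tfrac12y_i+\ii\theta_i,\quad
T=\log|t|^{-2}=\sum y_i,\quad s=1/T.
$$
After the first two steps of the resolution the coordinates are $1/y_i,$
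$\theta_i$ and $w.$ After the third there is one chart for each ordering of
the branches. Its coordinates are $\theta,$ $w$ and the bounded variables
$\rho_j=y_{j+1}/y_j,$ $0\le j\le k,$ where $y_{k+1}=1.$ Here $\rho_j$ defines
$B_j,$ and
\begin{equation}
\frac1{y_i}=\rho_i\cdots\rho_k,\quad
s=\frac{\rho_0\cdots\rho_k}{1+\rho_0+\dots+\rho_0\cdots\rho_{k-1}},\quad
\rho_j\pa_{\rho_j}=-\sum_{i\le j}y_i\pa_{y_i}.
\label{rho}\end{equation}
In particular $\psi$ lifts to a b-fibration over the logarithmic blow-up of
the disk, and $s$ is a total boundary defining function.

The bundle $\LT\Mm$ is defined by the frame
\begin{equation}
y_i(\pa_{\zeta_i}-\pa_{\zeta_0}),\ 1\le i\le k,\qquad \pa_{w_l},
\label{frame}\end{equation}
which is dual on the fibers to $d\zeta_i/y_i,$ $dw_l.$ We call
\begin{equation}
y_i\pa_{y_i},\quad y_i\pa_{\theta_i}\quad(0\le i\le k),\qquad
\pa_{w_l},\quad\pa_{\bar w_l}
\label{basic}\end{equation}
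the \emph{basic fields}. Let $\cA$ be the algebra of functions which remain
bounded under any number of them, and let
$\cS=\cA\cap\mathcal C^\infty(\Mm).$ Smooth functions of $z,$ $w$ and $\rho$
lie in $\cS.$ Since $y_i/y_0=\rho_0\cdots\rho_{i-1},$ the coefficients of the
fiber form $\ddb u$ in the frame \eqref{frame} are obtained from $u$ by
polynomials in the basic fields with coefficients in $\cS.$

Around an interior point $q$ of the chart introduce coordinates $(a,b),$ in a
polydisk of small fixed radius, by
\begin{equation}
\log t=\log t(q)-T(q)a_0,\quad \zeta_i=\zeta_i(q)+y_i(q)a_i\ (i\ge1),\quad
w=w(q)+b.
\label{box}\end{equation}
We call these local biholomorphisms into $M\setminus M_0$ \emph{boxes}. In a
box the fibers are the level sets of $a_0,$ and the functions $y_i/y_i(q)$
are affine and lie between $\frac12$ and $2.$ Thus $\cA$ consists of the
functions which are bounded in every $\mathcal C^m$ norm, uniformly over the
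boxes.

\begin{lemma}\label{spaces}
\textup{(a)} A function $u$ is in $\cA$ if and only if it is conormal and,
for each $i,$ all b-derivatives of $\pa_{\theta_i}u$ are $O(y_i^{-\infty}).$

\textup{(b)} Let $\varrho$ be $s$ or one of the $\rho_j.$ If $u\in\cA$ is
$O(\varrho^a)$ then $u\in\varrho^{a'}\cA$ for all $a'<a.$ If $u\in\cA$ tends
to zero at the boundary, so do its basic derivatives.
\end{lemma}

\begin{proof}
If $u\in\cA$ then $\pa_{\theta_i}^mu=O(y_i^{-m}),$ and on a circle
$\sup|\pa_\theta u|\le C_m\sup|\pa_\theta^mu|$ for $m\ge1.$ The same applies
to the derivatives of $u.$ Conversely, in a product of basic fields the decay
in the largest $y_i$ for which $\pa_{\theta_i}$ occurs absorbs all the
unbounded coefficients. Part (b) is interpolation between $\mathcal C^0$ and
$\mathcal C^m$ on the boxes.
\end{proof}

By (a), $\cS$ is closed under $\pa_{\rho_j},$ and an element of $\cS$ which
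vanishes at $B_j$ lies in $\rho_j\cS.$

\section{Global resolution and the reference metric}\label{Global}

Near a given point, any $z_i$ which does not vanish may be absorbed into
$z_0$ and counted among the $w_l.$ Two adapted charts are then related by a
permutation of the branches and by $\zeta_i'=\zeta_i+g_i(z,w),$
$w'=w'(z,w),$ with $g_i$ and $w'$ holomorphic. Both
$y_i'/y_i=1+2\Re g_i/y_i$ and $y_iz_i$ are in $\cS.$ So the $\rho_j$ change
by positive factors in $\cS,$ while \eqref{frame}, \eqref{basic} and the
coordinate b-vector fields change by matrices over $\cS.$ Hence $\Mm,$
$\LT\Mm,$ $\cA$ and $\cS$ are globally defined. There are partitions of unity
in $\cS,$ and we fix global defining functions $\varrho_j\in\cS$ for the
$B_j.$

A fiber volume form $\mu$ comes from the K\"ahler--Einstein metrics precisely
when $\omega=\ddb\log\mu$ is positive on the fibers and $\omega^n/n!=\mu.$ By
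ampleness there is a smooth Hermitian metric $\mu_0$ on
$K_{M/\mathbb D}^{-1}$ for which $\omega_0=\ddb\log\mu_0$ is a K\"ahler form
on $M.$ As a fiber volume form, $\mu_0$ is a smooth positive multiple of
$|d\zeta_1\cdots d\zeta_k\,dw|^2.$

The normalization of $M_0$ is immersed in $M.$ Extend the immersion to a
local diffeomorphism from a tubular neighborhood. On this neighborhood choose
a compactly supported function $\eta\ge0,$ smooth off the normalization,
which along it differs from $\log|z_i|^{-2}$ by a smooth function. Its values
at the preimages of a point of $M$ form an unordered collection $\eta_\beta.$
In an adapted chart this consists of $\eta_0,\dots,\eta_k,$ with $\eta_i-y_i$
smooth on $M,$ and finitely many smooth functions. Following Ruan \cite{Ru},
set
\begin{equation}
\mu_1=T^2\mu_0\prod_\beta(1+\eta_\beta/A)^{-2},\qquad
\omega_1=\ddb\log\mu_1,\qquad F=\log\frac{n!\,\mu_1}{\omega_1^n}.
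\label{ref}\end{equation}
Here and below $\pa$ and $\bar\pa$ act along the fibers.

\begin{lemma}\label{reference}
For large $A,$ $\omega_1$ is a positive definite Hermitian form on $\LT\Mm$
with coefficients in $\cS,$ and $F\in\cS.$
\end{lemma}

\begin{proof}
We have
$$
\omega_1=\omega_0-2\sum_\beta\frac{\ddb\eta_\beta}{A+\eta_\beta}
+2\sum_\beta\frac{\ii\pa\eta_\beta\wedge\bar\pa\eta_\beta}{(A+\eta_\beta)^2}.
$$
The forms $\ddb\eta_\beta$ and $\pa\eta_i-d\zeta_i$ are restrictions of
smooth forms on $M,$ so the coefficients are in $\cS.$ For large $A$ the
first two terms together are at least $\omega_0/2.$ Then $\omega_1$ dominates
a multiple of $\sum_{i\ge1}|d\zeta_i/y_i|^2+|dw|^2.$ Since $T/y_0$ is a
positive element of $\cS,$ both $\mu_1$ and $\omega_1^n$ are positive
$\cS$-multiples of $(y_1\cdots y_k)^{-2}\mu_0.$
\end{proof}

Write $\mu=e^f\mu_1$ and $\omega=\omega_1+\ddb f$ for the K\"ahler--Einstein
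volume form and metric. The equation for $f$ is
\begin{equation}
\Phi(f):=\log\frac{(\omega_1+\ddb f)^n}{\omega_1^n}-f-F=0.
\label{MA}\end{equation}
Its linearization is $\Delta-1,$ where $\Delta=\tr_\omega\ddb$ is $-\frac12$
times the non-negative Laplace--Beltrami operator. By the implicit function
theorem $f$ is smooth on $M\setminus M_0.$

We rely on two classical results.

\smallskip\noindent
(A) \cite{Au,Y1,CY,Ko}. Let $(X,\omega_1)$ be a complete, possibly compact,
K\"ahler manifold and $F$ a function on it. Suppose each point is the image
of the center of a fixed polydisk under a local biholomorphism in which
$\omega_1$ is uniformly positive, and $\omega_1$ and $F$ are uniformly
bounded in every $\mathcal C^m.$ Then \eqref{MA} has a solution which is
bounded in every $\mathcal C^m$ in these charts, with
$\omega_1+\ddb f\ge c\,\omega_1.$ The bounds and $c>0$ depend only on the
bounds for the data.

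\smallskip\noindent
(B) \cite{Y2,MY}. A holomorphic map between complete K\"ahler manifolds of
the same dimension, both with $\operatorname{Ric}=-g,$ does not increase the
volume form. In particular a complex manifold carries at most one such
metric.

\section{Bounds on $(\Delta-1)^{-1}$}\label{Bounds}

On a compact fiber the maximum principle gives
$\sup|u|\le\sup|(\Delta-1)u|.$ We apply this, and then weighted forms of it,
to derivatives of $f.$

\begin{proposition}\label{conormal}
The solution $f$ is in $\cA,$ and $\omega$ is uniformly equivalent to
$\omega_1.$
\end{proposition}

\begin{proof}
By Lemma~\ref{reference} and (A), the metrics are uniformly equivalent and
all fiber derivatives of $f$ are bounded in the boxes. Patching the fields
$\sum y_i\pa_{y_i}$ and $\sum y_i\pa_{\theta_i}$ gives global lifts of
$T\pa_T$ and $T\pa_\theta$ from the base, with coefficients bounded in every
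$\mathcal C^m$ in the boxes. The commutator of such a lift with a vertical
field is vertical.

Suppose that all derivatives of $f$ of order less than $m$ in $a_0,\bar a_0,$
and of any order in the fiber variables, are bounded. Let $Q$ be a product of
$m$ lifts. Applying $Q$ to \eqref{MA} expresses $(\Delta-1)Qf$ in terms of
derivatives which are already bounded. The maximum principle bounds $Qf,$ and
Schauder estimates in the boxes bound all its fiber derivatives. The lifts
and the vertical fields span the coordinate fields of a box uniformly, so the
induction continues.
\end{proof}

For $0<\delta\le1$ let $\cH_j^\delta$ be the space of $u\in\cA$ with
$\rho_j\pa_{\rho_j}u\in\rho_j^\delta\cA$ in each chart. By \eqref{rho},
$\rho_j\pa_{\rho_j}$ commutes with every basic field except
$y_i\pa_{\theta_i},$ $i\le j.$ In that case the commutator is
$-y_i\pa_{\theta_i},$ which maps $\cA$ to $\rho_j^\infty\cA$ by
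Lemma~\ref{spaces}. Thus $\cH_j^\delta$ contains $\cS$ and is closed under
basic derivatives and under composition with smooth functions. Its elements
approach boundary values at $B_j$ at the uniform rate $O(\rho_j^\delta).$

The local fields $\rho_j\pa_{\rho_j}$ agree modulo $\rho_j$ times b-vector
fields with coefficients in $\cS.$ Patch them to a global field $N_j.$
Differentiating \eqref{MA} and using the commutators just described gives
\begin{equation}
(\Delta-1)N_jf\in\varrho_j\cA.
\label{normal}\end{equation}
The basic derivatives of $\log\varrho_j$ are bounded, so
$(\Delta-1)\varrho_j^\delta\le-\frac12\varrho_j^\delta$ for small $\delta>0.$
The maximum principle then gives $N_jf=O(\varrho_j^\delta).$ By
Lemma~\ref{spaces},
\begin{equation}
f\in\cH_j^{\delta_0}\text{ for some }\delta_0>0\text{ and all }j.
\label{small}\end{equation}

To improve the exponent we first identify the boundary values. Let
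$\Sigma_j=\{x_i>0,\ x_0+\dots+x_j=1\},$ with coordinates $x_1,\dots,x_j,$ and
let $\mathcal T_j=\{\xi\in\mathbb C^j;\ \xi+\bar\xi\in\Sigma_j\}$ be the tube
over it. Near a point of $Y_j$ use an adapted chart with $k=j$ and put
$\xi_i=s\zeta_i,$ $x_i=sy_i.$

\begin{proposition}\label{limits}
Both $Y_j$ and $\mathcal T_j$ carry complete K\"ahler--Einstein metrics. The
second is $\ddb u_j,$ where $u_j(x)$ solves \eqref{realMA}, is symmetric in
$x_0,\dots,x_j,$ and has Hessian uniformly equivalent to that of
$-2\sum\log x_i.$ At the interior of $B_j,$ in the coordinates $(\xi,w),$
$\omega$ converges to the product of these metrics, and
\begin{equation}
f\big|_{B_j}=u_j+2\sum_{i=0}^j\log x_i+\text{a function on }Y_j.
\label{bv}\end{equation}
\end{proposition}

\begin{proof}
Let $e^U$ be the density of $\mu$ in the holomorphic fiber coordinates
$(\xi,w),$ so that $\det(U_{\alpha\bar\beta})=e^U.$ By \eqref{ref},
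\eqref{small} and Lemma~\ref{spaces}, $U$ converges locally with all
derivatives as $s\to0,$ and the limit is independent of $\Im\xi.$ A change of
chart alters $x$ only by a permutation and by $O(s).$ So the limit defines a
K\"ahler--Einstein metric on $\mathcal T_j\times Y_j',$ where $Y_j'$ is the
finite cover of $Y_j$ on which the branches are ordered.

This metric is uniformly equivalent to the limit of $\omega_1.$ By
\eqref{ref} the limit of $\mu_1$ is a product, and the limit of $\omega_1$ is
the product of
$$
-2\ddb\sum_{i=0}^j\log x_i\quad\text{and}\quad
\omega_0-2\ddb\sum\nolimits'\log(A+\eta_\beta),
$$
where the prime omits $\eta_0,\dots,\eta_j.$ Both factors are complete. The
limit of $F$ splits as a sum, and the limits of the boxes show that each
factor satisfies the hypotheses of (A). Hence $\mathcal T_j$ and $Y_j$ have
complete K\"ahler--Einstein metrics equivalent to these factors, and by (B)
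the limit of $\omega$ is their product. Again by (B), the volume form of the
tube is invariant under imaginary translations and permutations. Formula
\eqref{bv} is the logarithm of the ratio of the two limiting volume forms.
\end{proof}

\begin{proposition}\label{holder}
For every $\delta<1$ and every $j,$ $f\in\cH_j^\delta.$
\end{proposition}

\begin{proof}
We construct a better barrier. For $j\ge1$ let $c$ be the barycenter of
$\Sigma_j$ and set
$$
H=(x-c)\cdot\nabla u_j+2j.
$$
This is the derivative at $\lambda=1$ of the family of solutions
$u_j(c+\lambda(x-c))+2j\log\lambda$ of \eqref{realMA}, so $\Delta H=H$ on the
tube. By symmetry $\nabla u_j(c)=0.$ Integrating the Hessian along the
segment from $c$ to $x$ shows that $H-2j$ is comparable to the non-negative
function
$$
(x-c)\cdot\nabla\Big(-2\sum\log x_i\Big)=\frac2{j+1}\sum\frac1{x_i}-2(j+1).
$$
Hence $H$ is comparable to $\sum1/x_i.$ Where $x_0$ is bounded below,
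\eqref{bv} and Proposition~\ref{conormal} show that all derivatives of $H$
with respect to $\log x_1,\dots,\log x_j$ are $O(H).$ For $j=0$ take $H=1.$

Near $B_j$ the $j+1$ largest of the $\eta_\beta,$ say $\eta_0,\dots,\eta_j,$
are separated from the others. With a constant $A'>0$ to be chosen, put
$$
\hat x_i=\frac{\eta_i}{\eta_0+\dots+\eta_j},\qquad
G=A'+\sum\nolimits'\eta_\beta,\qquad h=\big(sH(\hat x)G\big)^\delta.
$$
Since $H$ is symmetric, $h$ is well defined near $B_j.$ In a chart,
$G/y_{j+1},$ $sy_0$ and $\hat x_i/(\rho_0\cdots\rho_{i-1})$ are positive
elements of $\cS.$ The bounds on $H$ therefore give
$\log(h/\rho_j^\delta)\in\cH_j^1.$ In particular $h$ is comparable to
$\varrho_j^\delta,$ and by \eqref{small}
$$
h^{-1}\Delta h=\Delta\log h+|\pa\log h|^2\in\cH_j^{\delta_0}.
$$
Recall that $s$ is constant on the fibers. By Proposition~\ref{limits} and
the concavity of the $\delta$th power, the boundary value of this function is
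$$
\frac{\Delta_{\mathcal T_j}H^\delta}{H^\delta}
+\frac{\Delta_{Y_j}G^\delta}{G^\delta}
\le\delta+\delta\,\frac{\Delta_{Y_j}G}{G}\le\delta+\frac C{A'}.
$$
Here $C$ is independent of $A',$ because the forms $\ddb\eta_\beta$ are
bounded by a multiple of $\omega_0.$ Fix $A'$ so that the right side is less
than $1.$ Then $(\Delta-1)h\le-c'h$ on $\{\varrho_j\le\epsilon\},$ for some
$c',\epsilon>0.$ The maximum principle on this part of each fiber, applied to
\eqref{normal}, gives $N_jf=O(\varrho_j^\delta).$ As $\delta<1$ is arbitrary,
Lemma~\ref{spaces} completes the proof.
\end{proof}

\begin{proof}[Proof of part \textup{(1)} of the Theorem]
The coefficients of $\omega$ form a uniformly positive matrix and lie in
every $\cH_j^\delta,$ $\delta<1.$ So they are conormal and their derivatives
in $\rho_j$ are $O(\rho_j^{\delta-1}).$ Integration along coordinate lines
gives the H\"older estimate.
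\end{proof}

\section{Formal solution of $(\Delta-1)u=g$}\label{Formal}

In this section and the next there are no triple points. The quotient of the
interior of $B_0$ by its circle fibers is $Y=M_0\setminus D.$ The quotient of
$B_1$ by its torus fibers is an interval bundle $W$ over $D,$ with fiber
variable $x\in[0,1]$ defined up to $x\mapsto1-x.$ The tube $\mathcal T_1$ is
a strip, so $u_1=\log(2\pi^2/\sin^2\pi x).$ By Proposition~\ref{limits} the
boundary values of $\Delta-1$ are
\begin{equation}
L_Y=\Delta_Y-1,\qquad L_W=\frac{\sin^2\pi x}{2\pi^2}\pa_x^2+\Delta_D-1.
\label{models}\end{equation}
Their ends will be compared with the operators
$$
I_\pm=\tfrac12\big((r\pa_r)^2\pm r\pa_r\big)+\Delta_D-1
\quad\text{on }(0,r_0)\times\tD.
$$
The indicial roots of $I_+$ are $\nu_i$ and $-\nu_i-1.$ Those of $I_-$ are
$\nu_i+1$ and $-\nu_i.$

Call $\Lambda\subset[0,\infty)$ \emph{admissible} if it is finite in bounded
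intervals, contains $\Gamma_+=\Gamma\setminus\{0\},$ and satisfies
$\Lambda+\Gamma\subset\Lambda.$ A function has a \emph{$\Lambda$-expansion to
order $a$} if it is a finite sum of terms $r^b(\log r)^pu_{b,p},$ with
$b\in\Lambda$ and $u_{b,p}\in\mathcal C^\infty(\tD),$ plus a remainder whose
b-derivatives are $O(r^{a-\epsilon})$ for every $\epsilon>0.$

\begin{lemma}\label{mellin}
Let $\Lambda$ be admissible. If $u$ has a $\Lambda$-expansion to order $0$
and $I_\pm u$ has one to order $a>0,$ then $u$ has one to order $a.$
\end{lemma}

\begin{proof}
This is the usual Mellin transform argument \cite{Me2}. Cut $u$ off near
$r=0$ and set $\hat u(\sigma)=\int r^{-\sigma}u\,dr/r,$ which is holomorphic
for $\Re\sigma<0.$ Then
$$
\hat u(\sigma)=\big(\tfrac12(\sigma^2\pm\sigma)+\Delta_D-1\big)^{-1}
\widehat{I_\pm u}(\sigma).
$$
The inverse is meromorphic, with poles at the indicial roots. In a vertical
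strip it is uniformly bounded on each Sobolev space for large $|\Im\sigma|.$
So $\hat u$ continues to $\Re\sigma<a,$ with poles only in $\Lambda$ and
rapid decay in vertical strips. Now shift the contour in the inversion
formula.
\end{proof}

On the ends of $Y$ let $y$ be the function $\eta_1$ of the transversal
branch, $r=1/y,$ and let $\varpi$ be a smooth retraction onto $\tD$ in the
normalization of $M_0.$ In an adapted chart, modulo $r^\infty\cA,$
$$
y=\zeta_1+\bar\zeta_1+\varphi(w),\qquad \varpi=w.
$$
The forms $\Theta=\ddb\varphi$ patch to a curvature form for the normal
bundle of $\tD.$ By Lemma~\ref{spaces} and averaging in $\theta_1,$ any
element of $r^{-\epsilon}\cA$ on $Y$ is, modulo $r^\infty\cA,$ a function of
$(r,\varpi).$ We regard it as such.

Define $v$ by writing the K\"ahler--Einstein volume form of $Y$ as
\begin{equation}
\mu_Y=2y^{-2}e^v\,\ii\pa y\wedge\bar\pa y\wedge\varpi^*\mu_D.
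\label{defv}\end{equation}
Then $v-f|_{B_0}$ is smooth up to $r=0.$ The volume form is continuous at
$B_0\cap B_1,$ and $s^2e^{u_1(x)}\sim2y^{-2}$ as $x=sy\to0.$ So $v$ vanishes
at $r=0,$ and Proposition~\ref{holder} gives $v\in r^\delta\cA$ for all
$\delta<1.$

For a function $U(y,w)$ we have, to infinite order,
$$
\pa\bar\pa U=U_y\pa\bar\pa\varphi+\pa_D\bar\pa_DU+U_{yy}\pa y\wedge\bar\pa y
+\pa y\wedge\bar\pa_DU_y+\pa_DU_y\wedge\bar\pa y.
$$
Take $U=\log(2y^{-2})+v$ and put
$\gamma=\omega_D+\ii\pa_D\bar\pa_Dv+r(yv_y-2)\Theta.$ The K\"ahler--Einstein
equation becomes, modulo $r^\infty\cA,$
$$
\frac{\gamma^{n-1}}{\omega_D^{n-1}}
\Big(1+\tfrac12y^2v_{yy}-\tfrac12|y\pa_Dv_y|_\gamma^2\Big)=e^v.
$$
Taking logarithms gives
\begin{equation}
I_+v=2r\tr\Theta+R\mod r^\infty\cA.
\label{reduced}\end{equation}
Here $R$ is a smooth function of the point of $\tD,$ of $r,$ and of the
b-derivatives of $v$ of order at most two. It vanishes to second order in $r$
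and these derivatives jointly.

\begin{lemma}[Rochon and Zhang \cite{RZ}]\label{cusp}
The function $v$ has a $\Gamma_+$-expansion to every order.
\end{lemma}

\begin{proof}
It has one, with no terms, to order $1.$ If it has one to order $a\ge1,$ then
by Taylor's formula the right side of \eqref{reduced} has one to order $a+1.$
Apply Lemma~\ref{mellin}.
\end{proof}

Linearizing shows that on the ends of $Y,$ modulo rapidly decreasing terms,
$L_Y-I_+$ is a b-differential operator whose coefficients have
$\Gamma_+$-expansions. By \eqref{models} the same is true of $L_W-I_-$ on the
ends of $W,$ with $r=x$ or $r=1-x.$

\begin{lemma}\label{solve}
Let $\Lambda$ be admissible and let $g$ be a smooth function on $Y,$ or on
the interior of $W,$ with a $\Lambda$-expansion to every order. Then
$L_Yu=g,$ respectively $L_Wu=g,$ has a solution of the same kind.
\end{lemma}

\begin{proof}
Extend $r$ to a positive function. For small $\epsilon>0$ either operator
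maps $r^{-\epsilon}$ to at most $-\frac12r^{-\epsilon}.$ So the solutions of
the Dirichlet problem on an exhaustion by compact domains are uniformly
$O(r^{-\epsilon}).$ By Schauder estimates a subsequence converges to a
solution whose basic derivatives are $O(r^{-\epsilon})$ for every
$\epsilon>0.$ Write the equation as $I_+u=g-(L_Y-I_+)u,$ or as
$I_-u=g-(L_W-I_-)u.$ Each application of Lemma~\ref{mellin} then raises the
order of the expansion by one.
\end{proof}

Let $\cP$ be the algebra of polyhomogeneous functions near $\pa\Mm$ which
have exponents in $\Gamma$ at both faces and lie in $s^{-\epsilon}\cA$ for
all $\epsilon>0.$ By Lemma~\ref{spaces} it is closed under basic derivatives,
and the coefficients at $B_0$ and $B_1$ are functions on $Y$ and $W.$ For
$m\in\Gamma$ let $\cP_m$ consist of the elements with all exponents at least
$m.$ Equivalently, these are $O(s^{m-\epsilon})$ for all $\epsilon>0.$ Write
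$m'$ for the successor of $m$ in $\Gamma.$ We extend functions off $B_j$ by
taking them independent of $\rho_j$ in each chart and patching.

By \eqref{bv}, $f|_{B_1}$ is smooth on $W.$ Subtract its extension from $f$
and restrict to $B_0.$ By Lemma~\ref{cusp} the result has a
$\Gamma_+$-expansion. Extending this too and adding the two extensions gives
a continuous $f_0\in\cP\cap\cA$ with $f_0=f$ on $\pa\Mm.$ By
Lemma~\ref{spaces}(b), $\omega_1+\ddb f_0$ equals $\omega$ on the boundary,
so it is positive nearby, and $\Phi(f_0)$ vanishes on the boundary. Thus
\begin{equation}
\Phi(f_0)\in\cP_1.
\label{start}\end{equation}
Let $L$ be the linearization of $\Phi$ at $f_0.$ It preserves each $\cP_m,$
commutes with functions of $s,$ and has the boundary values \eqref{models}.

\begin{proposition}\label{step}
For each $g\in\cP_m$ there exists $u\in\cP_m$ with $Lu-g\in\cP_{m'}.$
\end{proposition}

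\begin{proof}
The sets $\Lambda=(\Gamma-m)\cap[0,\infty)$ and $\Lambda\setminus\{0\}$ are
admissible. Since $s$ is a product of defining functions, the terms of
exponent $m$ in the expansion of $g$ at $B_0$ can be written as a finite sum
$\sum_ps^m(\log s)^pg_p.$ The $g_p$ are functions on $Y$ with
$\Lambda$-expansions. Solve $L_Yu'_p=g_p$ by Lemma~\ref{solve}, extend off
$B_0,$ and put $u'=\sum_ps^m(\log s)^pu'_p.$ Since $m+\Lambda\subset\Gamma,$
we have $u'\in\cP_m.$ The error $g'=g-Lu'\in\cP_m$ has only exponents greater
than $m$ at $B_0.$

Write the terms of exponent $m$ of $g'$ at $B_1$ in the same way. Their
coefficients are functions on $W$ with $(\Lambda\setminus\{0\})$-expansions.
Solving with $L_W$ and extending gives $u''\in\cP_m$ which removes these
terms. It has only exponents greater than $m$ at $B_0,$ so it does not
disturb the first step. Take $u=u'+u''.$
\end{proof}

\section{Polyhomogeneity for the Monge--Amp\`ere equation}\label{Phg}

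\begin{proof}[Proof of part \textup{(2)} of the Theorem]
We construct $f_m\in f_0+\cP_1,$ for $m\in\Gamma_+,$ with
$\Phi(f_m)\in\cP_m.$ By \eqref{start} we may take $f_1=f_0.$ Given $f_m,$ use
Proposition~\ref{step} to find $u\in\cP_m$ with $Lu+\Phi(f_m)\in\cP_{m'},$
and set $f_{m'}=f_m+u.$ Along the segment from $f_m$ to $f_{m'}$ the
coefficients of the linearization of $\Phi$ differ from those of $L$ by
$O(s^{1-\epsilon}).$ Hence
$$
\Phi(f_{m'})-\Phi(f_m)-Lu\in\cP_{m+1}\subset\cP_{m'},
$$
which completes the inductive step.

For small $s$ the form $\omega_1+\ddb f_m$ is positive. Comparing
$\Phi(f)=0$ with $\Phi(f_m)$ at the maximum and minimum of $f-f_m$ on a fiber
gives
$$
\sup|f-f_m|\le\sup|\Phi(f_m)|=O(s^{m-\epsilon})
$$
on that fiber. By Proposition~\ref{conormal} and Lemma~\ref{spaces},
$f-f_m\in s^{m-\epsilon}\cA$ for all $\epsilon>0.$ Since
$f_{m'}-f_m\in\cP_m,$ each term in the expansions of the $f_m$ is eventually
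independent of $m.$ So $f\in\cP,$ and the coefficients of $\omega$ are in
$\cP$ too.
\end{proof}

When $n=1$ one may start from the grafted metric, for which $f_0\in\cS$ and
$\Phi(f_0)\in s^2\cS$ by \cite[\S2]{MZ1}. Each model operator then has a
single positive indicial root, so Proposition~\ref{step} raises the degree in
the logarithms by at most one. Inductively, the correction of order $m$ is
$s^m$ times a polynomial of degree at most $m-1$ in $\log\varrho_0$ and
$\log\varrho_1$ with smooth coefficients. This is the count made in
\cite{MZ1}, and it gives log-smoothness. Away from the critical set we have
used only the complex structure of the fibers, so the argument also covers
the almost complex Lefschetz fibrations allowed there.

\section{The obstruction at a triple point}\label{Triple}

\begin{proposition}\label{triangle}
The function $u_2$ is not polyhomogeneous on any manifold obtained from the
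closed triangle by a finite sequence of blow-ups of corners.
\end{proposition}

\begin{proof}
After a dilation and the addition of a constant, $u_2$ becomes a solution $u$
of $\det\nabla^2u=e^u$ on $\{x,y>0,\ x+y<\pi\},$ invariant under the affine
symmetries of this triangle. Put $u=\log(4x^{-2}y^{-2})+v,$ so that
$v(x,y)=v(y,x)$ and
\begin{equation}
(1+\tfrac12x^2v_{xx})(1+\tfrac12y^2v_{yy})-\tfrac14(xyv_{xy})^2=e^v.
\label{vertex}\end{equation}
The triangle lies in $(0,\pi)^2$ and contains $(0,\ell)\times(0,\pi-\ell)$
for each $0<\ell<\pi.$ The tubes over these rectangles are products of
strips. With $\phi(x)=2\log(x/\sin x),$ (B) therefore gives
$$
\phi(x)+\phi(y)\le v\le\phi\Big(\frac{\pi x}\ell\Big)
+\phi\Big(\frac{\pi y}{\pi-\ell}\Big)
$$
on the smaller rectangle. Hence
\begin{equation}
v=O(x^2+y^2)\text{ at the origin},\qquad v\to\phi(y)\text{ as }x\to0.
\label{compare}\end{equation}
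Suppose that $u$ is polyhomogeneous on some iterated blow-up. We may assume
that the origin has been blown up.

\smallskip\noindent\emph{The vertex.}
The boundary hypersurfaces over the origin form a chain joining the two
edges. Along each there are projective coordinates $(r,q),$ monomial in $x$
and $y,$ with $r$ a defining function. By \eqref{compare} the exponents of
$v$ in $r$ have positive real part. The linear part of \eqref{vertex} is
$$
L_0=\tfrac12(x^2\pa_x^2+y^2\pa_y^2)-1,
$$
which is elliptic. Both $L_0$ and the nonlinear terms have constant
coefficients in $\log r$ and $\log q.$ Proceed upwards in the real part of
the exponent and downwards in the power of $\log r.$ Each coefficient then
solves a second order ordinary differential equation in $\log q,$ with
constant coefficients and an exponential polynomial on the right. So it is an
exponential polynomial. The expansion at this hypersurface is thus a formal
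series
\begin{equation}
\sum_{a,b}x^ay^bP_{a,b}(\log x,\log y)
\label{series}\end{equation}
with polynomials $P_{a,b}.$

Adjacent hypersurfaces give the same double expansion at their common corner,
so the series is the same along the whole chain. For the same reason,
\eqref{series} is obtained by expanding $v$ at the edge $x=0$ and then
expanding the coefficients as $y\to0.$

Consider the hypersurface created by the first blow-up, at which
\eqref{series} is ordered by the degree $a+b.$ The symmetry of $v$ shows that
the series is symmetric in $x$ and $y.$ By \eqref{compare} all its terms have
$\Re(a+b)\ge2,$ and the part of degree $2$ is homogeneous, with no factor of
$\log r.$ This part is annihilated by $L_0.$ The homogeneous solutions of
degree $2$ form a two-dimensional space, so
\begin{equation}
\text{the part of degree $2$ in \eqref{series} is a combination of $x^2$ and $y^2.$}
\label{deg2}\end{equation}

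\smallskip\noindent\emph{The edge.}
Use the coordinates $x$ and $\tau=y+x/2,$ in which the reflection preserving
the edge $x=0$ is $\tau\mapsto\pi-\tau.$ Write $u=\log(2x^{-2})+h.$ Then
\begin{equation}
\begin{gathered}
(1+\tfrac12x^2h_{xx})h_{\tau\tau}-\tfrac12x^2h_{x\tau}^2=e^h,\\
h=\log2-2\log(\tau-x/2)+v\sim\log\frac2{\sin^2\tau}
+\sum_{\Re a>0}x^a(\log x)^ph_{a,p}(\tau),
\end{gathered}
\label{edge}\end{equation}
where the leading term comes from \eqref{compare}. Every $h_{a,p}$ is
symmetric about $\pi/2.$ The substitution $y=\tau-x/2$ in \eqref{series}
preserves degrees and raises powers of $x$ by non-negative integers. So the
contribution of $v$ to $h_{a,p}$ is $O(\tau^{2-\Re a-\epsilon})$ as
$\tau\to0.$

Take $a$ of least real part in the sum, and $p$ maximal for this $a.$ Since
$h_{1,0}=1/\tau+O(\tau^{1-\epsilon})$ is not zero, $\Re a\le1.$ The nonlinear
terms do not contribute at this order, so
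\begin{equation}
\sin^2\tau\,h_{a,p}''=(2-a(a-1))h_{a,p}.
\label{ode}\end{equation}
The constant on the right has positive real part, so $|h_{a,p}|^2$ is convex.
Unless $(a,p)=(1,0)$ it also tends to zero at both ends, and hence vanishes.
Thus $xh_{1,0}$ is the only term with $\Re a\le1.$ For $a=1$ the solutions of
\eqref{ode} are spanned by $\cot\tau$ and $1-\tau\cot\tau.$ Symmetry and the
singularity $1/\tau$ give
\begin{equation}
h_{1,0}=\cot\tau+\frac2\pi(1-\tau\cot\tau)
=\frac1\tau-\frac\tau3+\frac{2\tau^2}{3\pi}+O(\tau^3).
\label{h1}\end{equation}

At $a=2$ the only nonlinear contribution is quadratic in $h_{1,0}$ and has no
logarithm. If the maximal $p$ were positive, \eqref{ode} would give
$h_{2,p}''=0.$ By symmetry $h_{2,p}$ would be a non-zero constant, contrary
to \eqref{deg2}. So $p=0,$ and the coefficient of $x^2$ in \eqref{edge} gives
$$
h_{2,0}''=\tfrac12(h_{1,0}')^2+\frac{h_{1,0}^2}{\sin^2\tau}
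=\tfrac14(h_{1,0}^2)''.
$$
By symmetry $h_{2,0}-\frac14h_{1,0}^2$ is constant, so
\begin{equation}
h_{2,0}=\frac1{4\tau^2}+\text{const}+\frac\tau{3\pi}+O(\tau^2).
\label{h2}\end{equation}

Since $\phi$ is even, \eqref{h1} and \eqref{h2} show that the terms of degree
$3$ in $v$ with $x$-exponent $0,$ $1$ or $2$ are
$$
\frac2{3\pi}x\tau^2+\frac1{3\pi}x^2\tau
=\frac2{3\pi}xy^2+\frac1\pi x^2y\mod x^3.
$$
Thus $P_{1,2}=2/(3\pi)$ and $P_{2,1}=1/\pi.$ This contradicts the symmetry of
\eqref{series}.
\end{proof}

\begin{proof}[Proof of part \textup{(3)} of the Theorem]
If there is a triple point then $Y_2$ is not empty, by \eqref{model}. The
fiber of $B_2$ over a point of $Y_2$ is the product of a torus and a hexagon
with charts $(x_1/x_0,x_2/x_1).$ This hexagon is $\overline\Sigma_2$ with its
vertices blown up. Further blow-ups of boundary faces of $\Mm$ change it only
by blow-ups of corners. Suppose the metric were polyhomogeneous on the
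resulting space. Then so would be $f=\log(\omega^n/\omega_1^n)-F,$ since the
ratio is continuous and positive, and so would be the restriction of $f$ to
the lift of the hexagon. By \eqref{bv} this contradicts
Proposition~\ref{triangle}.
\end{proof}

\section{Logarithms and non-integral powers}\label{Examples}

It remains to prove the last assertion of the Theorem. By taking products
with a fixed curve of genus two it suffices to treat $n=2.$ If the metric
were Lipschitz, or had only integral powers, the same would be true of $f,$
and so of the function $v$ in \eqref{defv}. The assertion therefore follows
from the next result.

\begin{proposition}
There is a semistable fibration with $n=2$ and no triple points for which the
expansion of $v$ contains non-zero terms in $r\log r$ and in $r^\nu,$ for
some $1<\nu\le\frac54.$
\end{proposition}

\begin{proof}
Let $\mathcal X\to\mathbb P^1$ be the blow-up of
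$\mathbb P^2\times\mathbb P^1$ at a point over $0.$ Its singular fiber has
two components, meeting in a line with normal bundles $\mathcal O(\pm1).$ Let
$E=\mathbb C/(\mathbb Z+\ii\mathbb Z),$ and let $M$ be a general,
sufficiently ample, hypersurface in $E\times\mathcal X,$ restricted over a
small disk. By Bertini's theorem and adjunction this is a semistable
fibration. Its double locus is a smooth ample curve
$D\subset E\times\mathbb P^1.$ Work in one of the two components of $M_0$ and
set
$$
\alpha=\int_D\Theta\ne0,\qquad \beta=2\pi\deg K_D>0,\qquad d=\deg(D\to E)>0.
$$

Choose $b\in E$ to be a regular value of the projection on every stratum of
$M_0.$ Let $E_m=\mathbb C/(4m\mathbb Z+\ii\mathbb Z),$ and let $C_m\to E_m$
be a double cover branched at $b+1,\dots,b+2m.$ Thus all the branching lies
in one half of the long torus $E_m.$ Put $M^{(m)}=M\times_EC_m.$ This is
smooth and has the local form \eqref{model}. Its double locus $D_m$ is
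connected, since $\pi_1(D)\to\pi_1(E)$ is onto by the Lefschetz theorem and
the double cover is branched.

Pull back the $\eta_\beta$ and the volume form $\mu_0$ to $M^{(m)}.$ Near
each ramification point let $\kappa$ be the coordinate on $C_m$ in which the
projection to $E$ is $b+\kappa^2.$ There multiply the pull-back of $\mu_0$ by
$e^{g(\kappa)}|\kappa|^{-2},$ where $g$ is a fixed smooth subharmonic
function, strictly subharmonic near $0$ and equal to $\log|\kappa|^2$ outside
a small disk. This gives a smooth metric on the relative anticanonical bundle
with $\omega_0>0,$ so $M^{(m)}$ is a semistable fibration. All these data,
together with the charts, partitions of unity and the retraction $\varpi,$
can be taken from a finite list of local models independent of $m.$ The
estimates of \S\ref{Bounds} use only (A), the maximum principle and interior
estimates, so they hold uniformly in $m.$ Taking $\delta=\frac34,$
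\eqref{reduced} becomes
\begin{equation}
I_+v=2r\tr\Theta+R,\qquad |v|\le C,\quad|R|\le Cr^{3/2}
\quad\text{on }(0,r_0]\times D_m,
\label{uniform}\end{equation}
with $C$ and $r_0$ independent of $m.$

By the Riemann--Hurwitz formula $D_m$ has area $8m\beta+4\pi md.$ So the mean
of $\tr\Theta$ is
$$
c=\frac\alpha{\beta+\pi d/2}\ne0.
$$
Averaging \eqref{uniform} shows that the mean of $v$ is
$\frac43c\,r\log r+O(r).$ This is the logarithmic term of \cite{RZ}.

Let $v_i,$ $c_i$ and $R_i$ be the coefficients of $v,$ $\tr\Theta$ and $R$ in
an orthonormal basis of eigenfunctions $\phi_i$ on $D_m,$ with
$-2\Delta_D\phi_i=\lambda_i\phi_i.$ If $1<\nu_i\le\frac54,$ variation of
parameters gives a constant $a_i$ such that
$$
v_i=-\frac{4c_i}{\lambda_i}r+a_ir^{\nu_i}
+\frac2{2\nu_i+1}\int_0^r\Big(\big(\tfrac r{r'}\big)^{\nu_i}
-\big(\tfrac{r'}r\big)^{\nu_i+1}\Big)R_i(r')\frac{dr'}{r'}.
$$
The integral is $O(r^{3/2}),$ so it suffices to show that for large $m$ there
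is such an index with $a_i\ne0.$

Suppose there is none. By \eqref{uniform}, $\sum v_i^2=O(m)$ and
$\sum R_i^2=O(mr^3).$ Evaluating at $r_0$ and using Minkowski's inequality
gives $\sum c_i^2/\lambda_i^2=O(m),$ the sum being over
$1<\nu_i\le\frac54.$ The same bound holds for the sum over $\nu_i>\frac54,$
because there $\lambda_i>\frac{13}{16}$ and $\tr\Theta$ is uniformly bounded.
Hence $\varphi=-2\sum_{\lambda_i>0}c_i\phi_i/\lambda_i$ satisfies
\begin{equation}
\ddb\varphi=\Theta-c\,\omega_{D_m},\qquad\|\varphi\|_{L^2}=O(\sqrt m).
\label{potential}\end{equation}

Let $\chi$ be the pull-back to $D_m$ of a cutoff in the real coordinate of
$E_m,$ measured from $b.$ Take it supported in $[2m+1,4m],$ equal to $1$ on
$[2m+2,4m-1],$ and with derivatives bounded independently of $m.$ Then
$\ddb\chi$ is bounded and supported in a set of bounded area. The support of
$\chi$ avoids the ramification and covers each point of $D$ a total of
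$4m+O(1)$ times. Also $\omega_{D_m}-\omega_0$ has a uniformly bounded
potential, by (A). Therefore
$$
\int_{D_m}\chi\,(\Theta-c\,\omega_{D_m})=4m(\alpha-c\beta)+O(1),
\qquad\alpha-c\beta\ne0.
$$
By \eqref{potential} the left side equals
$\int\varphi\,\ddb\chi=O(\sqrt m).$ This is impossible for large $m.$
\end{proof}

\end{document}
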